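\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theo}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{conjecture}[lem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\gf}{\mathfrak g}
\newcommand{\uf}{\mathfrak u}
\newcommand{\nf}{\mathfrak n}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\mathbf e}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
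\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title[Dimensions of spaces of cusp forms]
{Dimensions of spaces of cusp forms on bounded symmetric domains and zeta functions of cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the dimension of the space of holomorphic cusp forms for a neat arithmetic subgroup of any isotropic $\Q$-simple group of Hermitian type. We start from Godement's integral formula and treat the reciprocal of the weight like the time in a heat kernel. We show that only central unipotent elements contribute. The resulting formula holds for all scalar weights above the canonical one, and expresses the cusp terms by values of zeta functions of symmetric cones at non-positive integers. It extends Wakatsuki's theorem on Siegel modular forms to all bounded symmetric domains, including the exceptional ones and those not of tube type.
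\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper gives a closed formula for the dimension of the space of holomorphic cusp forms of a neat arithmetic group acting on a bounded symmetric domain. For cocompact groups the dimension was computed by Hirzebruch \cite{Hi} and Langlands \cite{La}. It is the covolume times a polynomial in the weight. In the non-cocompact case each cusp adds a correction term, and these terms have long been expected to be special values of zeta functions of symmetric cones. In unbounded $\Q$-rank this was known, to our knowledge, only for the split symplectic groups, where it is a theorem of Wakatsuki \cite{Wa}.

\subsection{Godement's formula}
Let $\bG$ be a connected, almost $\Q$-simple algebraic group of $\Q$-rank $q\ge1$. Let $G=\bG(\R)^0$, fix a Haar measure on $G$, and let $K$ be a maximal compact subgroup. We assume that $D=G/K$ is Hermitian and use its Harish-Chandra realization as a bounded domain. The irreducible factors of $D$ have a common genus $p$. On the simply connected cover of $\bG$ there is an automorphy factor $J(g,z)$ such that $J(g,z)^{-p}$ is the Jacobian determinant of $g$ at $z$. We call $k\in\Z$ \emph{admissible} if $J^k$ descends to $G$. Multiples of $p$ are admissible, and so is every integer if $\bG$ is simply connected.

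Let $\Gamma\subset\bG(\Q)\cap G$ be a neat arithmetic subgroup. It need not be a congruence subgroup. Let $S_k(\Gamma)$ be the space of holomorphic cusp forms with $F(\gamma z)=J(\gamma,z)^kF(z)$. Put
\[
\varphi(g):=J(g,0)^{-1},\qquad d_k:=\Big(\int_G|\varphi(g)|^{2k}dg\Big)^{-1}\quad(k\ge p).
\]
The formal degree $d_k$ is a polynomial in $k$. If $|\varphi|^k$ is integrable, then Godement's formula (see \cite{Go}, \cite{La}) says that
\begin{equation}\label{godement}
\dim S_k(\Gamma)=d_k\int_{\Gamma\bs G}\sum_{\gamma\in\Gamma}\varphi(x^{-1}\gamma x)^k\,dx .
\end{equation}
The difficulty is that the sum and the integral cannot be interchanged.

The integral was evaluated by Shimizu \cite{Sz} for Hilbert modular groups, and by Morita \cite{Mo} and Christian \cite{Ch} for Siegel modular forms of degree two. Groups of real rank one are treated in \cite{OW}. Using the Riemann--Roch theorem, Yamazaki \cite{Ya} and Tsushima \cite{Ts} handled degrees two and three. Mumford \cite{Mu} proved in general that the dimension is a polynomial in the weight. For isolated cusps, the relation with zeta values is the subject of \cite{SO} and \cite{Is}.

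There are also two general results of a different kind. Arthur's formula \cite{Ar} gives the sum of the multiplicities over a discrete series $L$-packet, but does not isolate the holomorphic member. Stern's $L^2$-index theorems \cite{St1}, \cite{St2} attach correction terms to the cusps by the heat equation method, and relate signature defects to zeta functions.

\subsection{Central unipotent elements}
Let $\cP$ be the set of groups $P=\mathbf P(\R)\cap G$, where $\mathbf P$ is a maximal proper rational parabolic subgroup. Let $N_P$ be the unipotent radical of $P$ and $U_P=\exp\uf_P$ the center of $N_P$. An element of $\Gamma$ is called \emph{central unipotent} if it lies in $U_P$ for some $P\in\cP$.

For Siegel modular groups, Shintani \cite{Sh} expressed the contribution of these elements to \eqref{godement} by zeta values. That the remaining elements contribute nothing was conjectured by several authors, see \cite{IS}, and proved in \cite{Wa}. The corresponding problem for other domains, for which see \cite{SO} and, for tube domains, \cite{Ib}, can be stated as follows.

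\begin{conjecture}\label{conj}
For neat $\Gamma$ and large $k$, only central unipotent elements contribute to \eqref{godement}. Their contribution is given by special values of the zeta functions of the cones in the spaces $\uf_P$.
\end{conjecture}

We prove both parts. The first one reads as follows.

\begin{theo}\label{thm-vanish}
Let $k$ be admissible and sufficiently large. Let $\mathcal S$ be either the set of non-unipotent elements of $\Gamma$, or the set of unipotent elements that are not central unipotent. Then $\sum_{\gamma\in\mathcal S}\varphi(x^{-1}\gamma x)^k$ is integrable over $\Gamma\bs G$ and its integral is zero.
\end{theo}

\subsection{The dimension formula}
Let $P\in\cP$. We often omit the index $P$. The realization of $D$ as a Siegel domain determines a symmetric cone $\Omega\subset\uf$. It is the open cone of squares of a Euclidean Jordan algebra structure on $\uf$, whose unit $\e$ and determinant $\Delta$ we normalize by
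\begin{equation}\label{phi-u}
\varphi(\exp u)=\Delta(\e-\ii u)^{-1},\qquad u\in\uf .
\end{equation}
We give $\uf$ the inner product $\tr(uu')$ and the associated measure. Let $r$ be the rank of $\uf$, and put
\[
m:=\dim\uf,\qquad w:=\tfrac12\dim N/U,\qquad \nu:=w/r,\qquad \sigma:=(m+w)/r .
\]
The simple summands of $\uf$ have a common rank $r_0$, and $m/r=1+(r_0-1)\kappa/2$ for an integer $\kappa\ge0$. The number $\nu$ is a non-negative integer. Writing $(x)_l=x(x+1)\cdots(x+l-1)$, we define the polynomial
\begin{equation}\label{def-b}
b_P(k):=\prod_{i=0}^{r_0-1}\Big(\big(k-\sigma-i\kappa/2\big)_{1+\nu+i\kappa}\Big)^{r/r_0}.
\end{equation}

Let $\Lambda=\log(\Gamma\cap U)$ and let $\Lambda^*$ be the dual lattice. Let $\bar\Gamma_P$ be the image of $\Gamma_P=\Gamma\cap P$ in $\GL(\uf)$, and $\Gamma_P'$ the kernel of this map. The zeta function of the cusp is
\[
\zeta_P(s):=\sum_{T\in(\Lambda^*\cap\Omega)/\bar\Gamma_P}\Delta(T)^{-s},
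\]
where $\bar\Gamma_P$ acts by the transpose. The continuation of $\zeta_P$ and its regularity at $-\nu$ will come out of our proof. Finally, define $y_P\colon G\to\Omega$ by $y_P(gK)=\Ad(g)\e$ for $g\in P$. The image under $y_P$ of the measure on $\Gamma_P'\bs G$ has the form
\begin{equation}\label{def-v}
v_P\vol(\uf/\Lambda)\,\Delta(y)^{-p}\,dy .
\end{equation}
This defines $v_P>0$, a normalized covolume of the Jacobi group $\Gamma'_P$. Our main result is the following.

\begin{theo}\label{thm-main}
For every admissible $k>p$ we have
\[
\dim S_k(\Gamma)=d_k\Big(\vol(\Gamma\bs G)+\sum_{P\in\Gamma\bs\cP}\frac{(2\pi)^{m_P+w_P}\,v_P}{b_P(k)}\;\zeta_P(-\nu_P)\Big).
\]
If $w_P=0$, the contribution of $P$ to the right hand side is exactly $\zeta_P(0)$.
\end{theo}

The invariants of the irreducible domains are as follows.
\[
\begin{array}{l|c|l|c}
G&p&\Omega&\nu\\ \hline
\mathrm{Sp}(2n,\R)&n+1&\text{real symmetric matrices}&n-r_0\\
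\mathrm{SU}(n,n')&n+n'&\text{complex Hermitian matrices}&n+n'-2r_0\\
\mathrm{SO}^*(2n)&2n-2&\text{quaternion Hermitian matrices}&2n-4r_0\\
\mathrm{SO}(2,n)&n&\R_+;\ \text{light cone in }\R^n&n-2;\ 0\\
E_{6(-14)}&12&\R_+;\ \text{light cone in }\R^8&10;\ 4\\
E_{7(-25)}&18&\R_+;\ \text{light cone in }\R^{10};\ \text{exceptional cone}&16;\ 8;\ 0
\end{array}
\]
We record two cases. Here $\zeta$ is the Riemann zeta function.

\begin{cor}\label{cor}
Let $Z(\Gamma)$ be the sum of $\zeta_P(0)$ over the zero-dimensional cusps.
\begin{enumerate}
\item Let $\bG$ be the special orthogonal group of an isotropic rational quadratic form of signature $(2,n)$, $n\ge3$. There is $c(\Gamma)\ge0$ such that for all $k>n$
\[
\dim S_k(\Gamma)=d_k\vol(\Gamma\bs G)+c(\Gamma)\,\zeta(2-n)\,(k-n/2)+Z(\Gamma).
\]
For even $n$ the middle term vanishes.
\item Let $\bG$ be simply connected of $\Q$-rank $3$, with $D$ the exceptional domain of dimension $27$. There is $c(\Gamma)\in\R$ such that for all $k>18$
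\[
\dim S_k(\Gamma)=d_k\vol(\Gamma\bs G)+c(\Gamma)(k-9)+Z(\Gamma).
\]
\end{enumerate}
\end{cor}

The same zeta values govern vector-valued forms. Let $\tau$ be an irreducible representation of $K$ whose canonical automorphy factor $J_\tau$ defines a holomorphic discrete series representation. Let $S_{\tau,k}(\Gamma)$ be the space of cusp forms for $J_\tau J^k$, and $d_{\tau,k}$ the corresponding formal degree.

\begin{theo}\label{thm-vector}
Let $\rho_P(k)$ be the rational function attached to $\tau$ by \eqref{def-rho}. For all sufficiently large $k\in p\Z$,
\[
\dim S_{\tau,k}(\Gamma)=d_{\tau,k}\Big(\vol(\Gamma\bs G)+\sum_{P\in\Gamma\bs\cP}(2\pi)^{m_P+w_P}v_P\,\rho_P(k)\,\zeta_P(-\nu_P)\Big).
\]
\end{theo}

\begin{remark}
We do not treat groups with torsion, and we do not evaluate $\zeta_P(-\nu_P)$ in terms of Bernoulli numbers, as is done for symmetric matrices in \cite{IS}.
\end{remark}

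\subsection{Method of proof}
The basic idea is taken from the work of Matz and M\"uller on analytic torsion \cite{MM}. They insert a heat kernel into the trace formula. As the time tends to zero, the kernel concentrates near $K$. Neatness then makes all non-unipotent terms exponentially small, and the unipotent terms are studied through their Jacobson--Morozov gradings and their behavior under dilation.

The function $\varphi^k$ concentrates in the same way as $k\to\infty$. In our situation the left hand side of \eqref{godement} is a polynomial in $k$, and the unipotent terms turn out to be rational functions of $k$. An exponentially small error must therefore vanish. So the asymptotic method gives an exact formula, even for weights at which \eqref{godement} is not available.

To compute the unipotent terms we attach a parabolic subgroup in $\cP$ to each unipotent $\gamma\ne1$, and group the terms accordingly. Grouping by canonical parabolic subgroups is due to Hoffmann \cite{Ho}. The fact that the Fourier transform of $\varphi^k$ along $U$ is supported in the cone is basic in \cite{Sh} and \cite{Wa}.

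The main point is the absolute convergence of the grouped sum. High in a cusp, we cut the relevant part of $\Gamma$ into progressions $\gamma\exp(\Z E)$ with $E$ in a closed cone. The sum of $\varphi^k$ along each progression nearly cancels. We show that the attached parabolic subgroup is constant along the progression, with a bounded number of exceptions, so the grouping does not destroy the cancellation. The separation of generic from exceptional points of a coset has a precedent in \cite{FL}. The constancy statement resembles a theorem of Cattani and Kaplan \cite{CK}. Our proof of it uses an invariant convex cone in the sense of \cite{Vi}, and no classification.

Section \ref{sec-prelim} collects structure theory and reduction theory. Section \ref{sec-test} treats the test functions, and Section \ref{sec-unip} the parabolic subgroup of a unipotent element. In Section \ref{sec-red} we prove convergence and remove the non-central terms. The central terms are computed in Section \ref{sec-central}, and the proofs are completed in Section \ref{sec-proof}.

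\section{Preliminaries}\label{sec-prelim}

Implied constants may depend on $\bG$, $\Gamma$ and $\tau$. They do not depend on $k$ unless this is indicated. We fix a $K$-invariant Euclidean norm on the Lie algebra $\gf$ of $G$, and let $\|g\|$ be the operator norm of $\Ad g$. For the structure theory recalled below see \cite[\S\S1--3]{BB}, \cite[Ch.~III]{AMRT} and \cite[Ch.~II, III]{Sa}. For Jordan algebras see \cite{FK}.

\subsection{Rational roots}
Choose a minimal rational parabolic subgroup $\mathbf P_0$ and a maximal $\Q$-split torus in it. Let $A$ be the identity component of the real points of this torus. The root system is of type $C_q$ or $BC_q$. Its elements are $\pm\eps_i\pm\eps_j$ ($i\neq j$), $\pm2\eps_i$ and possibly $\pm\eps_i$. The simple roots are $\alpha_i=\eps_i-\eps_{i+1}$ for $i<q$, and $\alpha_q=2\eps_q$ or $\eps_q$. For $a\in A$ we write $a_i=a^{\eps_i}$.

Define $H_j\in\operatorname{Lie}A$ by $\eps_i(H_j)=1$ for $i\le j$ and $\eps_i(H_j)=0$ for $i>j$. It gives a grading $\gf=\bigoplus_{|i|\le2}\gf(i)$. The standard maximal parabolic subgroup $P_j$ has Lie algebra $\gf(0)+\gf(1)+\gf(2)$, nilradical $\nf_j=\gf(1)+\gf(2)$, and $\uf_{P_j}=\uf_j:=\gf(2)$. Every $P\in\cP$ is the normalizer of $\uf_P$.

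We write $P'\le P$ if $\uf_{P'}\subset\uf_P$. This holds if and only if $P'=P_i$ and $P=P_j$ with $i\le j$, for some choice of $\mathbf P_0$. In that case $\Omega_{P'}\subset\overline\Omega_P$. The groups $P'\le P$ fall into finitely many $\Gamma_P$-conjugacy classes, and $\Gamma\bs\cP$ is finite.

\subsection{Cones}\label{ss-cones}
The group $P$ acts transitively on $\Omega$, and $K\cap P$ fixes $\e$. We write $gu$ for $\Ad(g)u$. For $g\in P$ we have $\Delta(gu)=\Delta(g\e)\Delta(u)$ and $|\det(g|\uf)|=\Delta(g\e)^{m/r}$. The invariant measure on $\Omega$ is $d^*y=\Delta(y)^{-m/r}dy$. We also use the following standard facts.
\begin{enumerate}
\item[(a)] Acting on the compact dual, $\exp(\uf+\ii\overline\Omega)$ maps $D$ into itself.
\item[(b)] For $X\in\uf$, the map $(\ad X)^2\colon\gf(-2)\to\gf(2)$ corresponds to the quadratic representation of $X$. It is bijective if and only if $\Delta(X)\ne0$.
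\item[(c)] $p=2m/r+\nu$.
\end{enumerate}

The polynomials on $\uf$ that transform under $\mathbf P$ by the rational character $\det(\cdot|\uf)^2$ form a line. This line is defined over $\Q$ and contains $\Delta^{2m/r}$. The same argument applies to the dual space. Hence
\begin{equation}\label{discrete}
|\Delta(u)|\gg1\qquad\text{for }u\in\Lambda\cup\Lambda^*\text{ with }\Delta(u)\neq0 .
\end{equation}

We justify \eqref{def-v}. The rational characters of $\mathbf P$ form a group of rank one. Evaluation at $H_j$ therefore gives $|\det(g|\nf)|=\Delta(g\e)^\sigma$. The identity component of the kernel of $\mathbf P\to\GL(\uf)$ has no non-trivial rational character, so $\Gamma_P'$ is a lattice in the kernel of $P\to\GL(\uf)$. Since $G=PK$, the image measure is a finite multiple of $\Delta(y)^{-\sigma}d^*y=\Delta(y)^{-p}dy$.

The group $\bar\Gamma_P$ is arithmetic in the reductive image of $\mathbf P$ in $\GL(\uf)$. It is neat, so it and its transpose act freely on $\Omega$.

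\subsection{Reduction theory}
Let $N_0$ be the real unipotent radical of $\mathbf P_0$. Put
\[
A^+:=\{a\in A: a^{\alpha_i}\ge1\text{ for all }i\},\qquad \delta(a):=\det(\Ad a|\operatorname{Lie}N_0).
\]
The space $\Gamma\bs G$ is covered by finitely many Siegel sets \cite{Bo}. Hence there are finitely many choices of $(\mathbf P_0,A)$ and a compact set $\Xi\subset G$ such that
\begin{equation}\label{siegel}
\int_{\Gamma\bs G}|\Phi(x)|\,dx\ll\sum_{(\mathbf P_0,A)}\int_{A^+}\sup_{\xi\in\Xi}|\Phi(a\xi)|\,\delta(a)^{-1}da
\end{equation}
for continuous functions $\Phi$ on $\Gamma\bs G$.

\begin{lem}\label{lem-red}
Let $a\in A^+$.
\begin{enumerate}
\item For compact $B\subset G$ we have $\#(\Gamma\cap aBa^{-1})\ll_B\delta(a)$.
\item If $\gamma\in\Gamma\setminus P_j$, then $\|a^{-1}\gamma a\|^{\dim G}\gg a^{\alpha_j}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma a\in aB$. The $N_0$-component of $\gamma a$ lies in $a\omega a^{-1}$, for a fixed compact $\omega\subset N_0$. Choose $\gamma_1\in\Gamma\cap N_0$ that moves this component into a fixed compact set. Then $a$ and $\gamma_1\gamma a$ lie in a fixed Siegel set. By the Siegel property, $\gamma_1\gamma$ lies in a fixed finite set. A comparison of volumes in $N_0$ leaves $O(\delta(a))$ possibilities for $\gamma_1$.

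(2) Let $v$ be a rational generator of $\bigwedge^m\uf_j\subset\bigwedge^m\gf$. In the module generated by $v$, the weight of $v$ has multiplicity one. Every other weight is obtained from it by subtracting a non-empty sum of roots of $\nf_j$. The vector $\gamma v$ lies in a fixed lattice and is not a multiple of $v$. So it has a component of norm $\gg1$ in one of these other weight spaces. Thus $\|a^{-1}\gamma av\|\gg a^{\alpha_j}$.
\end{proof}

\section{The test functions}\label{sec-test}

\subsection{Basic properties}
The function $\varphi^{-1}$ extends to a regular function on the simply connected cover of $\bG_\C$. It is non-zero exactly on the big cell $P^+K_\C P^-$, which contains every $g$ with $g\cdot0\in D$. In the usual Cartan coordinates $|\varphi|=\prod_i(\cosh t_i)^{-1}$. Hence $|\varphi|\le1$, with equality only on $K$, and
\begin{equation}\label{phi-est}
|\varphi(g)|\ll\|g\|^{-1/2},\qquad |\varphi(gg')|\asymp|\varphi(g)|\quad\text{for $g'$ in a compact set.}
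\end{equation}
Fix an integer $k_0\ge2\dim G$ with $|\varphi|^{k_0}\in L^1(G)$, and put $k_1:=k_0+p+2$. By \eqref{phi-est}, $|\varphi(x^{-1}\gamma x)|^{k_0}$ is bounded by a multiple of the integral of $|\varphi|^{k_0}$ over $x^{-1}\gamma xB$, where $B$ is a fixed compact neighborhood of $1$. Lemma \ref{lem-red}(1) bounds the overlap of these sets. So
\begin{equation}\label{trivial}
\sum_{\gamma\in\Gamma}|\varphi(x^{-1}\gamma x)|^{k_0}\ll\delta(a),\qquad x\in a\Xi,\ a\in A^+ .
\end{equation}
In view of \eqref{siegel}, any power saving over \eqref{trivial} gives integrability.

We treat the scalar and the vector-valued case together. Put $\psi:=1$ in the first case and $\psi(g):=\tr(J_\tau(g,0)^{-1})/\dim\tau$ in the second. For admissible $k$ let
\[
f_k:=\psi\,\varphi^k .
\]
The function $\psi$ is invariant under conjugation by $K$ and regular on the big cell. It satisfies $|\psi|\le1$ on $G$, being an average of matrix coefficients of unit vectors. Godement's formula holds for $S_{\tau,k}(\Gamma)$ and $k\ge k_0$, with $f_k$ and $d_{\tau,k}$ in place of $\varphi^k$ and $d_k$.

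Let $P\in\cP$ and let $u\in\uf$ have eigenvalues $u_1,\dots,u_r$. By the polydisc theorem, $\psi(\exp u)$ is a Laurent polynomial in the $1-\ii u_i$, symmetric within each simple summand of $\uf$. Since it is bounded, it is a polynomial in their inverses. Hence there is a finite expansion
\[
\psi(\exp u)=\sum_\lambda c_\lambda\,\phi_\lambda\big((\e-\ii u)^{-1}\big)
\]
in spherical polynomials, where $\lambda$ consists of one partition for each summand. Let $\Gamma_\Omega$ be the gamma function of the cone. By the Laplace transform formula \cite[Lemma XI.2.3]{FK},
\begin{equation}\label{fourier}
f_k(\exp u)=\int_\Omega e^{\ii\tr(uT)}\hat f_k(T)\,dT,\qquad
\hat f_k(T):=e^{-\tr T}\Delta(T)^{k-m/r}\sum_\lambda\frac{c_\lambda\phi_\lambda(T)}{\Gamma_\Omega(\lambda+k)} .
\end{equation}
The same formula evaluates the Mellin transform of $\hat f_k$. We put
\begin{equation}\label{def-rho}
\rho_P(k,s):=\int_\Omega\hat f_k(T)\Delta(T)^{s-\sigma}dT=\sum_\lambda c_\lambda\frac{\Gamma_\Omega(\lambda+k+s-\sigma)}{\Gamma_\Omega(\lambda+k)},\qquad\rho_P(k):=\rho_P(k,0).
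\end{equation}
Up to a constant, $\Gamma_\Omega(k)=\prod_{i=0}^{r_0-1}\Gamma(k-i\kappa/2)^{r/r_0}$. Pairing the factor $i$ of $\Gamma_\Omega(k-\sigma)$ with the factor $r_0-1-i$ of $\Gamma_\Omega(k)$ gives $\Gamma_\Omega(k)/\Gamma_\Omega(k-\sigma)=b_P(k)$. So $\rho_P(k)=1/b_P(k)$ in the scalar case. As $\lambda$ is integral, $\rho_P(k)$ is always a rational function of $k$. By (c) of \S\ref{ss-cones}, all zeros of $b_P$ are at most $p-1$.

\subsection{Non-unipotent elements}
The next lemma is the counterpart of the reduction to unipotent elements in \cite[\S3]{MM}.

\begin{lem}\label{lem-neat}
There is $0<\theta<1$ such that $|\varphi(g)|\le\theta$ whenever $\Ad g$ has the same eigenvalues as $\Ad\gamma$ for some non-unipotent $\gamma\in\Gamma$.
\end{lem}

\begin{proof}
The characteristic polynomial of $\Ad\gamma$ is integral of fixed degree. By neatness its roots are not all roots of unity. Only finitely many such polynomials have all roots of modulus at most $2$. By Kronecker's theorem, the spectral radius of $\Ad\gamma$ is therefore at least $1+c$, with $c>0$ independent of $\gamma$. So $\|g\|\ge1+c$. This condition defines a closed set disjoint from $K$, and $|\varphi|$ tends to zero at infinity.
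\end{proof}

\subsection{Sums along lines}
Let $\cN:=\bigcup_{P\in\cP}\Ad(G)\overline\Omega_P\setminus\{0\}$.

\begin{lem}\label{lem-line}
Let $g\in G$ and $E\in\cN$. Put $g_t:=g\exp(tE)$ and $M:=\max_{t\in\R}|\varphi(g_t)|$. Let $b\ge1$, let $\Sigma\subset\Z$ have at most $b$ elements, and let $k\ge2$.
\begin{enumerate}
\item $\int_\R f_k(g_t)\,dt=0$.
\item $\big|\sum_{t\in\Z\setminus\Sigma}f_k(g_t)\big|+\sum_{t\in\Sigma}|f_k(g_t)|\ll_b kM^k$.
\item If $\|E\|\le b$, then $M^l\ll_{b,l}\|E\|\sum_{t\in\Z\setminus\Sigma}|\varphi(g_t)|^l$ for every $l\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\Phi(t)=f_k(g_t)$ is rational of degree $O(k)$. By (a) of \S\ref{ss-cones}, $g_t$ lies in the big cell for $\operatorname{Im}t\ge0$, so $\Phi$ has no poles there. The polynomial $\varphi(g_t)^{-1}$ is non-constant by \eqref{phi-est}, so $\Phi(t)=O(t^{-2})$ at infinity. Cauchy's theorem gives (1).

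The real and imaginary parts of $\Phi$ have $O(k)$ intervals of monotonicity, and $|\Phi|\le M^k$. By (1),
\[
\Big|\sum_{t\in\Z}\Phi(t)\Big|\le\int_\R|\Phi'(t)|\,dt\ll kM^k .
\]
This gives (2).

Let $t^*$ be a point where the maximum $M$ is attained. The interval $|t-t^*|\le2b^2/\|E\|$ contains at least $1/\|E\|$ integers outside $\Sigma$. On this interval $|\varphi(g_t)|\gg_bM$ by \eqref{phi-est}. This gives (3).
\end{proof}

\section{Unipotent elements and parabolic subgroups}\label{sec-unip}

Let $0\ne X\in\gf$ be nilpotent. Choose an $\mathfrak{sl}_2$-triple for $X$ with semisimple element $h$, and let $\gf=\bigoplus_i\gf_i$ be the grading by $\ad h$. Let $\mu=\mu(X)\ge2$ be the largest eigenvalue of $\ad h$. It is also the largest integer with $(\ad X)^\mu\ne0$. The space
\[
\uf(X):=\gf_\mu=(\ad X)^\mu\gf
\]
depends only on $X$.

\begin{lem}\label{lem-par}
Assume that $X$ is rational.
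\begin{enumerate}
\item There is a unique $P(X)\in\cP$ with $\uf_{P(X)}=\uf(X)$.
\item If $X\in\uf_P$, then $\mu(X)=2$ and $P(X)\le P$, with equality if and only if $\Delta(X)\ne0$. Conversely, if $\mu(X)=2$, then $X\in\uf_{P(X)}$.
\item Let $\mu(X)\ge3$ and $P=P(X)$. Then $\exp X\exp u$ is $N_P$-conjugate to $\exp X$ for every $u\in\uf_P$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take the triple over $\Q$, and choose $(\mathbf P_0,A)$ so that $h\in\operatorname{Lie}A$ is dominant. Then $\eps_1(h)\ge\dots\ge\eps_q(h)\ge0$ and $\eps_1(h)>0$. Let $j$ be the number of indices $i$ with $\eps_i(h)=\eps_1(h)$. The list of roots shows that $\mu=2\eps_1(h)$ and $\gf_\mu=\uf_j$.

(2) If $X\in\gf(2)$, then $(\ad X)^3=0$ and $\uf(X)=(\ad X)^2\gf(-2)\subset\gf(2)$. Now use (b) of \S\ref{ss-cones}. The converse holds because $X\in\gf_2$.

(3) We keep the choices made in (1). The gradings by $h$ and $H_j$ commute, and $\gf(2)=\gf_\mu$. For $0<i<\mu$ we thus have $\gf_i\subset\gf(0)+\gf(1)$. This applies to $i=2$ and to $i=\mu-2$.

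Write $u=[W,X]$ with $W\in\gf_{\mu-2}$, and decompose $W=W_0+W_1$ with $W_i\in\gf_{\mu-2}\cap\gf(i)$. Then
\[
[W_0,X]\in\gf_\mu\cap(\gf(0)+\gf(1))=0 .
\]
So $u=[W_1,X]$ with $W_1\in\nf_P$. Further brackets with $W_1$ or $X$ have $h$-weight greater than $\mu$ and vanish. Hence $\Ad(\exp W_1)X=X+u$ and $[X,u]=0$.
\end{proof}

In particular, $\exp X\in\Gamma$ is central unipotent if and only if $\mu(X)=2$. The next proposition is the key to convergence.

\begin{prop}\label{prop-const}
Let $X\in\gf$ be nilpotent, possibly zero, and let $E\in\cN$ commute with $X$. Put $X_t=X+tE$. Outside a set of at most $\dim G$ real numbers $t$, we have $X_t\ne0$, and both $\mu(X_t)$ and $\uf(X_t)$ are independent of $t$.
\end{prop}

\begin{proof}
We first construct an invariant cone. Let $\ii\ell$ be the differential of $\varphi$ at $1$. Then $\ell$ is a real $K$-invariant linear form on $\gf$, and it is non-zero on each simple ideal. Put
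\[
C:=\{Y\in\gf:\ell(\Ad(g)Y)\ge0\text{ for all }g\in G\}.
\]
This is a closed $G$-invariant cone. If $\pm Y\in C$, then $\ell$ vanishes on the ideal generated by $Y$, so $Y=0$. By \eqref{phi-u} we have $\ell=\tr$ on $\uf_P$. Since $G=KP$, it follows that $\overline\Omega_P\subset C$. Hence $E\in C$.

The element $X_t$ is nilpotent for all $t\in\C$. Let $\Sigma$ be the set of $t\in\C$ at which the rank of $\ad X_t$ is not maximal. It lies in the zero set of a non-zero minor, so $\#\Sigma\le\dim G$. There are finitely many complex nilpotent orbits, so one of them, say $\mathcal O$, contains almost all $X_t$. For $t\notin\Sigma$, the orbit of $X_t$ lies in $\overline{\mathcal O}$ and has the same dimension as $\mathcal O$. Thus $X_t\in\mathcal O$ for all $t\notin\Sigma$.

Fix a real $t_0\notin\Sigma$ and use the grading attached to $X_{t_0}$. The vector $E$ is tangent to $\mathcal O$ at $X_{t_0}$, so it lies in the image of $\ad X_{t_0}$. It also lies in the kernel. By $\mathfrak{sl}_2$-theory, $E\in\gf_{\ge1}$. Its component in $\gf_1$ is
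\[
E_1=\lim_{s\to\infty}e^{s}\Ad(\exp(-sh))E\in C .
\]
The image of $-1\in\SL(2,\R)$ lies in $\Ad G$ and acts on $\gf_1$ by $-1$. So $-E_1\in C$, and therefore $E_1=0$. We conclude that $X_t\in\gf_{\ge2}$ for all real $t$.

Let $Q$ be the complex parabolic subgroup with Lie algebra $\gf_{\ge0}\otimes\C$. For $t\notin\Sigma$, the centralizer of $X_t$ has dimension $\dim\gf_0+\dim\gf_1$. So the $Q$-orbit of $X_t$ has dimension at least $\dim\gf_{\ge2}$. It is therefore the unique open orbit in $\gf_{\ge2}\otimes\C$. Thus $X_t$ is $Q$-conjugate to $X_{t_0}$. Since $Q$ preserves $\gf_\mu\otimes\C$, the proposition follows.
\end{proof}

\section{Reduction to central unipotent elements}\label{sec-red}

From now on let $k\ge k_1$. We decompose
\begin{equation}\label{decomp}
\sum_{\gamma\in\Gamma}f_k(x^{-1}\gamma x)=1+\cK^{\rm nu}(x)+\sum_{P\in\cP}\big(\cK^{\rm c}_P(x)+\cK_P^{\rm nc}(x)\big).
\end{equation}
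Here $\cK^{\rm nu}$ is the sum over the non-unipotent elements. The functions $\cK_P^{\rm c}$ and $\cK_P^{\rm nc}$ are the sums over the unipotent elements $\exp X\ne1$ with $P(X)=P$, and with $\mu(X)=2$ and $\mu(X)\ge3$, respectively. All series converge absolutely and locally uniformly.

\subsection{Convergence}
\begin{prop}\label{prop-conv}
We have
\[
\int_{\Gamma\bs G}|\cK^{\rm nu}(x)|\,dx\ll k\theta^k,\qquad
\int_{\Gamma\bs G}\sum_{P\in\cP}\big(|\cK_P^{\rm c}(x)|+|\cK_P^{\rm nc}(x)|\big)\,dx<\infty .
\]
\end{prop}

\begin{proof}
Let $x=a\xi$ with $a\in A^+$ and $\xi\in\Xi$. Put $\eta:=(4q\dim G)^{-1}$. Choose $j$ so that $\eta^j\log a^{\alpha_j}$ is maximal, and put $R:=a^{\alpha_j}$. Then
\begin{equation}\label{gap}
a^{\alpha_i}\le R^\eta\quad(i<j),\qquad R\ge\big(\max_ia^{\alpha_i}\big)^{\eta^q}.
\end{equation}
In this proof $\uf$, $\Omega$ and $\Lambda$ belong to $P_j$. Fix $E_0\in\Lambda\cap\Omega$, independently of $x$.

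\emph{Step 1: distant elements.} Call a coset $\gamma\exp\Lambda\subset\Gamma\cap P_j$ \emph{near} if it contains an element $\gamma$ with $\|a^{-1}\gamma a\|\le R^\eta$. Suppose that $\gamma\in\Gamma$ lies in no near coset. Then $\|a^{-1}\gamma a\|\gg R^\eta$, by definition or by Lemma \ref{lem-red}(2). By \eqref{phi-est},
\begin{equation}\label{far}
|f_k(x^{-1}\gamma x)|\ll R^{-\eta/2}|\varphi(x^{-1}\gamma x)|^{k_0}.
\end{equation}
If $\gamma$ is not unipotent, Lemma \ref{lem-neat} gives an extra factor $\theta^{k-k_0-1}$ on the right.

\emph{Step 2: a direction for each near coset.} The eigenvalues of $\Ad(\gamma\exp u)$ do not depend on $u\in\uf$. So either all elements of a near coset are unipotent, or none is. In the second case put $E:=E_0$.

In the first case let $i<m$ be maximal with $E:=(\Ad\gamma-1)^iE_0\ne0$. The vector $E$ lies in $\Lambda$, depends only on the coset, and is fixed by every element of the coset. Moreover
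\[
E=\lim_{n\to\infty}\tbinom ni^{-1}\Ad(\gamma)^nE_0\in\overline\Omega .
\]
By \eqref{gap}, the norm of $\Ad\gamma$ on $\uf$ is $\ll(a_1/a_j)^2R^\eta\le R^{2q\eta}$. Hence $\|E\|\ll R^{2qm\eta}\le R^{1/2}$.

All eigenvalues of $a$ on $\uf$ are at least $R$. So in both cases
\[
E':=\Ad(x^{-1})E\in\cN,\qquad\|E'\|\ll R^{-1/2}.
\]

\emph{Step 3: cancellation.} Split each near coset into progressions $L=\gamma\exp(\Z E)$. We apply Lemma \ref{lem-line} with $g=x^{-1}\gamma x$, the vector $E'$, and $l=k_0$. Put
\[
S_L:=\sum_{\gamma'\in L}|\varphi(x^{-1}\gamma'x)|^{k_0}.
\]
If $L$ is not unipotent, then $M\le\theta$ by Lemma \ref{lem-neat}. The contribution of $L$ to $\cK^{\rm nu}(x)$ is then $\ll k\theta^{k-k_0}R^{-1/2}S_L$.

If $L$ is unipotent, then $\log(\gamma\exp tE)=\log\gamma+tE$. By Proposition \ref{prop-const}, all but at most $\dim G$ elements of $L$ occur in one and the same sum $\cK_P^{\rm c}$ or $\cK_P^{\rm nc}$. So $L$ contributes $\ll kR^{-1/2}S_L$ to $\sum_P(|\cK_P^{\rm c}(x)|+|\cK_P^{\rm nc}(x)|)$.

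Now add these bounds and \eqref{far}, and use \eqref{trivial}. We obtain
\[
|\cK^{\rm nu}(x)|\ll k\theta^kR^{-\eta/2}\delta(a),\qquad
\sum_P\big(|\cK_P^{\rm c}(x)|+|\cK_P^{\rm nc}(x)|\big)\ll kR^{-\eta/2}\delta(a).
\]
By \eqref{gap}, $R^{-\eta/2}$ is integrable over $A^+$. The proposition follows from \eqref{siegel}.
\end{proof}

We may therefore unfold the sum over $\cP$. The integral of \eqref{decomp} over $\Gamma\bs G$ equals
\begin{equation}\label{unfold}
\vol(\Gamma\bs G)+\int_{\Gamma\bs G}\cK^{\rm nu}+\sum_{P\in\Gamma\bs\cP}\Big(\int_{\Gamma_P\bs G}\cK_P^{\rm c}+\int_{\Gamma_P\bs G}\cK_P^{\rm nc}\Big),
\end{equation}
and all these integrals converge absolutely.

\subsection{Vanishing of the non-central terms}
\begin{prop}\label{prop-nc}
For every $P\in\cP$ we have $\int_{\Gamma_P\bs G}\cK_P^{\rm nc}(x)\,dx=0$.
\end{prop}

\begin{proof}
Let $\Gamma_N=\Gamma\cap N$. By Fubini's theorem it suffices to show that $n\mapsto\cK_P^{\rm nc}(nx)$ has integral zero over $\Gamma_N\bs N$. This space is compact, so we may treat each $\Gamma_N$-conjugacy class separately. The class of $\gamma$ gives a finite multiple of the absolutely convergent integral
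\[
\int_{\mathcal C}f_k(x^{-1}\gamma'x)\,d\gamma' .
\]
Here $\mathcal C\cong N_\gamma\bs N$ is the $N$-conjugacy class of $\gamma$, with its invariant measure.

Let $E\in\Omega$. Since $U$ is central in $N$, Lemma \ref{lem-par}(3) shows that $\mathcal C$ is stable under right multiplication by $\exp(tE)$. On $N_\gamma\bs N$ this map is left multiplication by an element of $N$ that normalizes $N_\gamma$. Such an element acts unipotently on the Lie algebra of $N_\gamma$, so the map preserves the measure.

We thus have a proper, free, measure preserving action of $\R$ on $\mathcal C$. By Lemma \ref{lem-line}(1), the integrand has integral zero over each of its orbits.
\end{proof}

\section{The central unipotent contribution}\label{sec-central}

Fix $P\in\cP$ and write $\bar\Gamma=\bar\Gamma_P$. The computation in this section follows the pattern of \cite{Sh}. We include the continuation of $\zeta_P$, so that no case has to be excluded.

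\begin{prop}\label{prop-central}
The series $\zeta_P(s)$ converges for large $\operatorname{Re}s$. It extends meromorphically to $\C$ and is holomorphic at $-\nu$. Moreover
\[
\int_{\Gamma_P\bs G}\cK_P^{\rm c}(x)\,dx=(2\pi)^{m+w}v_P\,\rho_P(k)\,\zeta_P(-\nu).
\]
\end{prop}

For $y=g\e\in\Omega$ with $g\in P$, and for $P'\le P$, put
\[
\Theta(y):=\sum_{u\in\Lambda}f_k(\exp g^{-1}u),\qquad
\Theta_{P'}(y):=\sum_{0\neq u\in\Lambda,\ P(u)=P'}f_k(\exp g^{-1}u).
\]
By Lemma \ref{lem-par}(2) we have $\Theta=1+\sum_{P'\le P}\Theta_{P'}$ and $\cK_P^{\rm c}=\Theta_P\circ y_P$. Let $\Omega_t=\{y\in\Omega:\Delta(y)=t\}$, and write $d^*y=d^1y\,dt/t$. For a $\bar\Gamma$-invariant function $\Phi$ put
\[
\langle\Phi\rangle(t):=\int_{\bar\Gamma\bs\Omega_t}\Phi(y)\,d^1y .
\]
By \eqref{def-v} and Proposition \ref{prop-conv} we have the absolutely convergent expression
\begin{equation}\label{mellin0}
\int_{\Gamma_P\bs G}\cK_P^{\rm c}=v_P\vol(\uf/\Lambda)\int_0^\infty\langle\Theta_P\rangle(t)\,t^{-\sigma}\frac{dt}t .
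\end{equation}

\subsection{The singular terms}
\begin{lem}\label{lem-slice}
For each $t>0$ we have $\big\langle1+\sum_{P'\le P}|\Theta_{P'}|\big\rangle(t)<\infty$. For $t\le1$ we have $\langle|\Theta_P|\rangle(t)\ll_kt^{k-k_0-1}$.
\end{lem}

\begin{proof}
Cover $\bar\Gamma\bs\Omega_1$ by finitely many Siegel sets for the image of $\mathbf P$ in $\GL(\uf)$. Each belongs to a choice of $\mathbf P_0\subset\mathbf P$, for which $P=P_j$, say.

Let $m_1$ and $m_2$ be the multiplicities of the roots $2\eps_i$ and $\eps_i\pm\eps_{i'}$. Suppose that $j\ge2$. By $\mathfrak{sl}_2$-theory, any non-zero rational root vector for $\eps_2-\eps_1$ maps $\gf_{2\eps_1}$ injectively into $\gf_{\eps_1+\eps_2}$. So $m_1\le m_2$. It also follows that the roots of the image of $\mathbf P$ are the $\eps_i-\eps_{i'}$ with $i,i'\le j$, each with multiplicity $m_2$.

We thus have to consider points $y=t^{1/r}a\xi\e$, where $\xi$ lies in a compact set of automorphisms of $\Omega$ preserving $\Delta$, and
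\[
a_1\ge\dots\ge a_j,\qquad a_1\cdots a_j=1 .
\]
The measure is $\delta_1(a)^{-1}da$, with $\delta_1(a)=\prod_{i<i'\le j}(a_i/a_{i'})^{m_2}$. For $j=1$ the quotient is compact and $a=1$. In all cases $\langle1\rangle<\infty$.

We claim that
\begin{equation}\label{count-u}
\sum_{u\in\Lambda}\big|\varphi\big(\exp(a\xi)^{-1}u\big)\big|^{k_0}\ll\prod_\beta\max(1,a^\beta)\le\delta_1(a),
\end{equation}
where $\beta$ runs over the weights of $\uf$ with multiplicity. The first inequality holds because $|\varphi(\exp u)|=\prod_i(1+u_i^2)^{-1/2}\ll(1+\|u\|)^{-1}$, the weight spaces are rational, and $k_0\ge2m$.

For the second inequality put $x_i=\log a_i$. Since $\prod_\beta a^\beta=1$, the logarithm of the product is
\[
m_1\sum_i|x_i|+\frac{m_2}2\sum_{i<i'}|x_i+x_{i'}| .
\]
As $m_1\le m_2$, it suffices to show that
\[
2\sum_i|x_i|+\sum_{i<i'}|x_i+x_{i'}|\le2\sum_{i<i'}(x_i-x_{i'}).
\]
The left side is convex and the right side is linear, so we need only check the edges of the chamber. On an edge we may assume that $l$ coordinates equal $l'$ and $l'$ coordinates equal $-l$, where $l,l'\ge1$ and $l+l'=j$. The two sides are then $ll'(j+2+|l-l'|)$ and $2ll'j$. Since $|l-l'|\le j-2$, the claim follows.

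Choose $E\in\Lambda\cap\Omega_{P_1}\subset\gf_{2\eps_1}$ and split $\Lambda$ into progressions $u+\Z E$. The vector $E'=t^{-1/r}(a\xi)^{-1}E$ lies in $\cN$ and has norm $\ll t^{-1/r}a_1^{-2}$. For fixed $t$, Proposition \ref{prop-const}, Lemma \ref{lem-line} and \eqref{count-u} give
\[
\sum_{P'\le P}|\Theta_{P'}(y)|\ll_{k,t}a_1^{-2}\delta_1(a).
\]
The function $a_1^{-2}$ is integrable over the chamber. This proves the first assertion.

Now let $t\le1$. On each progression, $\Delta$ either vanishes identically or has at most $r$ zeros. Hence
\[
|\Theta_P(y)|\ll_k\|E'\|\sum_{u\in\Lambda,\ \Delta(u)\ne0}\big|\varphi\big(\exp t^{-1/r}(a\xi)^{-1}u\big)\big|^k .
\]
This is trivial if $\|E'\|\ge1$, and otherwise follows from Lemma \ref{lem-line} with $l=k$. Each value of $|\varphi|$ in the sum is at most $t/|\Delta(u)|$, which is $\ll t$ by \eqref{discrete}. It is also at most the corresponding value for $t=1$. By \eqref{count-u} we get $|\Theta_P(y)|\ll_kt^{k-k_0-1}a_1^{-2}\delta_1(a)$, which gives the second assertion.
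\end{proof}

\begin{lem}\label{lem-power}
We have $\langle\Theta-\Theta_P\rangle(t)=\sum_ic_it^{\beta_i}$, a finite sum with distinct real exponents $\beta_i$ and non-zero coefficients $c_i$.
\end{lem}

\begin{proof}
The term $\langle1\rangle$ is constant. By Lemma \ref{lem-slice} we may unfold the sum over each of the finitely many $\Gamma_P$-classes of $P'<P$. The class of $P'$ gives
\[
I(t)=\int_{\bar\Gamma_1\bs\Omega_t}\Theta_{P'}(y)\,d^1y,
\]
where $\bar\Gamma_1$ is the stabilizer of $\uf_{P'}$ in $\bar\Gamma$.

Write $P'=P_i$ and $P=P_j$. Let $\bar N\subset\GL(\uf)$ be the image of the unipotent radical $N_{P'}N_P$ of $P'\cap P$. Let $z_s\in\GL(\uf)$ be the image of $\exp s(H_j-H_i)$. Both $\bar N$ and $z_s$ act trivially on $\uf_{P'}$, so they leave $\Theta_{P'}$ invariant. Since $\bar\Gamma_1\cap\bar N$ is cocompact in $\bar N$, the integral $I(t)$ is a constant multiple of an integral over $\bar\Gamma_1\bar N\bs\Omega_t$.

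The element $z_s$ normalizes $\bar N$ and commutes with $\bar\Gamma_1$ modulo $\bar N$. It maps $\Omega_t$ to $\Omega_{e^{cs}t}$, where $c>0$, and preserves $d^1y$. It multiplies the quotient measure by $e^{c's}$ for some real $c'$. Hence $I(e^{cs}t)=e^{c's}I(t)$, and $I$ is a multiple of a real power of $t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop-central}}
Let $g^*$ denote the transpose of $g$ on $\uf$. By \eqref{fourier} and Poisson summation,
\begin{equation}\label{poisson}
\Theta(y)=\frac{(2\pi)^m}{\vol(\uf/\Lambda)}\Delta(y)^{m/r}\sum_{T\in\Lambda^*\cap\Omega}\hat f_k(2\pi g^*T),\qquad y=g\e .
\end{equation}

First let $\psi=1$. Then $\Theta(y)$ is a positive constant times
\[
\Delta(y)^k\sum_{T\in\Lambda^*\cap\Omega}\Delta(T)^{k-m/r}e^{-2\pi\tr(Ty)} .
\]
For $y\in\Omega_1$, the inequality of the means and \eqref{discrete} give $\tr(Ty)\ge r\Delta(T)^{1/r}\gg1$. Hence there is $c>0$ such that
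\[
\langle\Theta\rangle(t)\le t^ke^{-c(t^{1/r}-1)}\langle\Theta\rangle(1),\qquad t\ge1 .
\]
By Lemmas \ref{lem-slice} and \ref{lem-power}, $\langle\Theta\rangle(t)$ is finite and grows at most like a power of $t^{-1}$ as $t\to0$.

For general $\psi$, the terms of \eqref{poisson} are bounded by a multiple, depending on $k$, of the terms for $\psi=1$ at the point $y/2$. So in both cases $\langle\Theta\rangle$ decays rapidly at infinity. Moreover, for large $\operatorname{Re}s$ the integral
\[
Z(s):=\int_0^\infty\langle\Theta\rangle(t)\,t^{s-\sigma}\frac{dt}t
\]
converges and can be computed term by term.

We unfold the sum over $T$. For $S\in\Omega$, a change of variables that moves $S$ to $\e$ gives
\[
\int_\Omega\hat f_k(g^*S)\,\Delta(y)^{s-\nu}d^*y=\Delta(S)^{\nu-s}\rho_P(k,s).
\]
Since $m/r-\sigma=-\nu$ and $r\nu=w$, we obtain
\begin{equation}\label{zeta1}
Z(s)=\frac{(2\pi)^{m+w-rs}}{\vol(\uf/\Lambda)}\,\rho_P(k,s)\,\zeta_P(s-\nu).
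\end{equation}
For $\psi=1$ and real $s$ all terms are positive, so this also proves the convergence of $\zeta_P$.

On the other hand, Lemma \ref{lem-power} gives
\begin{equation}\label{zeta2}
Z(s)=\int_1^\infty\langle\Theta\rangle(t)\,t^{s-\sigma}\frac{dt}t+\int_0^1\langle\Theta_P\rangle(t)\,t^{s-\sigma}\frac{dt}t+\sum_i\frac{c_i}{s+\beta_i-\sigma}.
\end{equation}
By Lemma \ref{lem-slice}, this continues $Z$ to the half-plane $\operatorname{Re}s>\sigma+k_0+1-k$. That half-plane contains $0$, because $k\ge k_1$ and $\sigma<p$.

The integral \eqref{mellin0} converges absolutely at infinity, while $\langle\Theta\rangle$ decays rapidly. This forces $\beta_i<\sigma$ for all $i$. So $Z$ is holomorphic at $0$, and
\[
\frac{c_i}{\beta_i-\sigma}=-\int_1^\infty c_it^{\beta_i-\sigma}\frac{dt}t .
\]
Inserting this into \eqref{zeta2}, we find
\begin{equation}\label{zeta3}
Z(0)=\int_0^\infty\langle\Theta_P\rangle(t)\,t^{-\sigma}\frac{dt}t .
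\end{equation}

For $\psi=1$, the function $\rho_P(k,s)$ is holomorphic and non-zero in the above half-plane. Since $k$ can be taken arbitrarily large, \eqref{zeta1} continues $\zeta_P$ to $\C$, and shows that it is holomorphic at $-\nu$. The formula of the proposition now follows from \eqref{mellin0}, \eqref{zeta3} and \eqref{zeta1}. \qed

\section{Proof of the main results}\label{sec-proof}

\subsection{Dependence on the weight}
We use the following results of \cite[\S3]{Mu}; see also \cite{Ha}. Let $\bar X$ be a smooth projective toroidal compactification of $\Gamma\bs D$, whose boundary $\partial$ is a divisor with normal crossings. Automorphic vector bundles have canonical extensions to $\bar X$, compatible with tensor products. Cusp forms are the sections of these extensions that vanish along $\partial$. If $\cL_k$ is the extension belonging to $J^k$, then $\cL_p=\omega_{\bar X}(\partial)$. This is the pull-back of an ample line bundle on the Baily--Borel compactification.

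\begin{lem}\label{lem-poly}
The function $\dim S_k(\Gamma)$ is a polynomial on the set of admissible $k>p$. The function $\dim S_{\tau,k}(\Gamma)$ is a polynomial on the set of sufficiently large $k\in p\Z$.
\end{lem}

\begin{proof}
This is Mumford's argument. We have $S_k(\Gamma)=H^0(\bar X,\omega_{\bar X}\otimes\cL_{k-p})$, and $\cL_{k-p}$ is nef and big for $k>p$. By the Kawamata--Viehweg vanishing theorem, the dimension is an Euler characteristic, and hence a polynomial in $k$. In the vector-valued case, the projection formula identifies the dimension with the Hilbert function of a coherent sheaf on the Baily--Borel compactification.
\end{proof}

\subsection{Proof of Theorems \ref{thm-vanish}, \ref{thm-main} and \ref{thm-vector}}
Let $\Pi(k)$ be the polynomial of Lemma \ref{lem-poly}. Let $\Pi'(k)$ be the right hand side of the formula in Theorem \ref{thm-main} or Theorem \ref{thm-vector}. The formal degree is a polynomial in $k$ by Harish-Chandra's formula, so $\Pi'$ is a rational function.

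Combine Godement's formula with \eqref{unfold} and Propositions \ref{prop-nc} and \ref{prop-central}. For large $k\in p\Z$, they show that $\Pi(k)-\Pi'(k)$ is the formal degree times $\int_{\Gamma\bs G}\cK^{\rm nu}$. By Proposition \ref{prop-conv}, this tends to zero exponentially. A rational function with this property is zero, so $\Pi=\Pi'$.

This proves Theorem \ref{thm-vector}. It also proves the formula of Theorem \ref{thm-main} for all admissible $k>p$, since no $b_P$ vanishes there. Returning to \eqref{unfold} in the scalar case, we see that $\int_{\Gamma\bs G}\cK^{\rm nu}=0$ for every admissible $k\ge k_1$. Together with Propositions \ref{prop-conv} and \ref{prop-nc}, this is Theorem \ref{thm-vanish}.

It remains to consider a cusp with $w=0$. Then $D$ is the tube $\uf+\ii\Omega$, with base point $\ii\e/2$, and $y_P(z)=2\operatorname{Im}z$. The centralizer of $U$ is compact modulo $U$, so $\Gamma'_P=\exp\Lambda$ by neatness.

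The contribution of $P$ does not depend on the Haar measure. We choose the one that gives $K$ volume one and induces $\Delta(y')^{-2m/r}dx'\,dy'$ on $D$, where $z=x'+\ii y'$. Then $v_P=2^m$. By \cite[Proposition XIII.1.2]{FK},
\begin{equation}\label{tube}
d_k=(4\pi)^{-m}\frac{\Gamma_\Omega(k)}{\Gamma_\Omega(k-m/r)}=(4\pi)^{-m}b_P(k).
\end{equation}
Hence $d_k(2\pi)^mv_P/b_P(k)=1$, as claimed. \qed

\subsection{Proof of Corollary \ref{cor}}
In both cases the zero-dimensional cusps are those with $w=0$, so together they contribute $Z(\Gamma)$.

For the orthogonal group, \eqref{tube} and \eqref{def-b} show that $d_k$ is a positive multiple of $(k-n/2)(k-n+1)_{n-1}$. A one-dimensional cusp has $m=r=1$, $\nu=n-2$ and $b_P(k)=(k-n+1)_{n-1}$. The value $\zeta_P(-\nu)$ is a positive multiple of $\zeta(2-n)$. This gives (1).

For the exceptional domain, $d_k$ is a multiple of $(k-9)(k-13)_9(k-17)_{17}$. A cusp with $r=2$ has $\kappa=\nu=8$ and $\sigma=13$, so $b_P(k)=(k-13)_9(k-17)_{17}$. A cusp with $r=1$ contributes a multiple of $\zeta(-16)=0$. This gives (2). \qed

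\end{document}
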